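\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\title{Large atoms in super-strong non-homogeneous magnetic fields:
reduction of the Pauli operator to the field lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\rd}{{\rm d}}
\newcommand{\bB}{{\bf B}}
\newcommand{\bA}{{\bf A}}
\newcommand{\bn}{{\bf n}}
\newcommand{\bR}{{\bf R}}
\newcommand{\bC}{{\bf C}}
\newcommand{\bsigma}{\boldsymbol{\sigma}}
\newcommand{\bpi}{\boldsymbol{\pi}}
\newcommand{\e}{\varepsilon}
\newcommand{\D}{{\cal D}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cT}{{\cal T}}
\newcommand{\DM}{{\rm DM}}
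\newcommand{\HS}{{\rm HS}}
\newcommand{\one}{{\bf 1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\maketitle

\begin{abstract}
We find the leading order ground state energy of an atom with large nuclear
charge $Z$ in a non-homogeneous magnetic field of strength $Z^3$ or more.
Semiclassical theory fails in this regime, which Lieb, Solovej and Yngvason
solved for constant fields. The field may vary on the scale of the atom. At
strength $Z^3$ it may also vanish, and its field lines may be closed or chaotic.
The energy is given by a density matrix functional on the field lines. Closed
lines carry an explicit phase, which can make the leading term oscillate with
$Z$. We also obtain the exact strong field asymptotics of the eigenvalue sum of
the Pauli operator, and we show that only closed field lines can support a
density of zero modes proportional to the field strength. The main tools are:

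(i) the uniform Lieb-Thirring inequality of Erd\H os and Solovej;

(ii) a limit theorem for the Dirac operator in a tube, one magnetic length wide,
around a typical field line.
\end{abstract}

\medskip\noindent
{\it Running title:} Atoms in super-strong non-homogeneous fields

\tableofcontents

\section{Introduction}

\subsection{Notations}

A magnetic field $\bB=\nabla\times\bA$ on $\bR^3$, with $\bA,\bB\in C^4$, defines
the Dirac operator $\D=\bsigma\cdot(-i\nabla+\bA)$ on $L^2(\bR^3;\bC^2)$. Its square
$\D^2=(-i\nabla+\bA)^2+\bsigma\cdot\bB$ is the Pauli kinetic energy. Fix a finite sum
$V(x)=\sum_k z_k|x-R_k|^{-1}$ with $z_k>0$. The Hamiltonian of $N$ electrons,
with nuclei of charges $Zz_k$ at the points $R_k/Z$, is
\begin{equation}\label{HN}
 H_N=\sum_{i=1}^N\big(\D_i^2-Z^2V(Zx_i)\big)+\sum_{i<j}\frac1{|x_i-x_j|}
\end{equation}
on $\bigwedge^NL^2(\bR^3;\bC^2)$. An atom corresponds to $V(x)=|x|^{-1}$.
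For $\lambda>0$ the ground state energy is
$$
 E(\lambda,Z,\bB):=\min_{0\le N\le\lambda Z}\ \inf{\rm spec}\,H_N ,\qquad H_0:=0 .
$$
The minimum over $N$ allows unbound electrons to leave. It can be omitted,
with $N=\lfloor\lambda Z\rfloor$, when zero is in the essential spectrum of $\D^2$.

\subsection{Summary of previous results}

Lieb, Solovej and Yngvason \cite{LSY-I,LSY-II} determined the energy as
$Z\to\infty$ for a constant field of any strength $B$. For $B\ll Z^3$ it is given
by the semiclassical Magnetic Thomas-Fermi theory. In the {\it super-strong}
regime, $B\sim Z^3$, the motion along the field remains quantum mechanical. The
limit theory is then a functional of one dimensional density matrices, one for each
straight field line. In the {\it hyper-strong} regime, $\eta=B/Z^3\to\infty$, the
atomic energy is asymptotic to $Z^3(\ln\eta)^2E^\HS(\lambda)$, where
\begin{equation}\label{HS}
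 E^\HS(\lambda):=\inf\Big\{\int_\bR f'^2-f(0)^2+\frac12\int_\bR f^4\ :\
 \int_\bR f^2\le\lambda\Big\}.
\end{equation}
This infimum equals $-\frac\lambda4+\frac{\lambda^2}8-\frac{\lambda^3}{48}$ for
$\lambda\le2$, and $-\frac16$ for $\lambda\ge2$ \cite{LSY-I}. The limit $B\to\infty$ at
fixed $Z$ was treated in \cite{BSY}.

Erd\H os and Solovej \cite{ES-I,ES-II} extended the semiclassical regime
$B\ll Z^3$ to non-homogeneous fields. They then proved
\cite[Theorem 3.1]{ES} that for $\bB\in C^4$ and $W\ge0$
\begin{equation}\label{ESLT}
 \Tr(\D^2-W)_-\le c\int\Big(W^{5/2}+|\bB|W^{3/2}+(|\bB|+L_c^{-2})L_c^{-1}W\Big).
\end{equation}
Here $L_c=\max\{L_m,L_v\}$. The length $L_m(x)$ is the supremum of all $r$ with
$\sup|\bB|\le r^{-2}$, and $L_v(x)$ is the supremum of all $r$ with
$r^k\sup|\nabla^k\bB|\le\inf|\bB|$ for $k=1,\dots,4$. In both conditions $\sup$ and
$\inf$ refer to the ball of radius $r$ about $x$.

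A stated motivation for (\ref{ESLT}), in \cite{ES} and in its companion
\cite{ES-IV}, was to extend the super-strong theory to non-homogeneous
fields. To our knowledge this problem has remained open. We solve it here.

An upper bound of the right order is not enough for this purpose. One needs the
exact asymptotics of $\Tr(\D^2-W)_-$ for the field $b\bB$ as $b\to\infty$, with
Planck's constant fixed. For nonvanishing fields of constant direction, Raikov
\cite{Ra} studied this limit for the eigenvalue counting function. For fields of
variable direction the closest results are Savale's trace formulas
\cite{Sa-1,Sa-2}. They concern the Dirac operator without electric potential on
a compact manifold, with a contact form as vector potential. The difficulty in
general is that the answer is not local. It depends on entire field lines, and
these need not admit a global cross section.

\subsection{Density of zero modes}

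The term linear in $W$ in (\ref{ESLT}) is forced by the zero modes of $\D$
discovered by Loss and Yau \cite{LY}. Their density is $O(b)$ by \cite{ES}, and
the examples of \cite{ES-III} attain this order. Erd\H os \cite{E} asked how the
number of zero modes is related to the geometry of the field. We show that their
density is asymptotically at most $b|\bB(x)|/(2\pi\ell(x))$, where $\ell(x)$ is the
period of the field line through $x$. In particular it is $o(b)$ unless the
closed field lines fill a set of positive volume.

\subsection{Organization of the proof}

The limit theory is defined in Section \ref{sec:lines} and the results are stated
in Section \ref{sec:main}. Section \ref{sec:apriori} lists the apriori estimates.
It is the only place where (\ref{ESLT}) enters. In Section \ref{sec:super} we
reduce the many-body problem to the eigenvalue sum by convexity, and in Section
\ref{sec:sum} we reduce the eigenvalue sum to a local Weyl law.

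The Weyl law is the main step. Erd\H os and Solovej \cite{ES} introduced curved
tubes of width $b^{-1/2}$ in order to estimate $\D^2$ up to bounded errors. We need
errors that tend to zero. In Section \ref{sec:cyl} we therefore let the tube follow
the shear and the twist of the neighboring field lines, and we compute the Dirac
operator to the next order. In Section \ref{sec:weyl} we pass to the limit in a
single tube. The operator is never decoupled into tubes; we only average its
spectral density over them. Hence there is no localization error, and no
uniformity with respect to the field line is needed.

The hyper-strong regime is treated in Section \ref{sec:hyper}. The Appendix
contains the proofs of the technical lemmas and of an example.

\medskip
{\it Convention:} The letters $c,C$ denote positive constants independent of $b$
and $Z$. We write $t_\pm=\max\{\pm t,0\}$. The density of an operator $\gamma\ge0$
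is $\rho_\gamma(x)=\tr\gamma(x,x)$, where $\tr$ is the spin trace. The Coulomb energy is
$D(\rho)=\frac12\iint\rho(x)\rho(y)|x-y|^{-1}$, and $D^{1/2}$ is called the Coulomb
norm.

\section{Field lines of the magnetic field}\label{sec:lines}

From now on $\bB$ denotes the shape of the field. It is divergence free and, with
a fixed constant $M$,
\begin{equation}\label{M}
 \bB\in C^4(\bR^3;\bR^3),\qquad \|\nabla^k\bB\|_\infty\le M,\quad k=0,\dots,4 .
\end{equation}

\subsection{The Dirac operator of a field line}

On $\Omega:=\{\bB\ne0\}$ we set
$$
 \bn:=\frac{\bB}{|\bB|},\qquad w:=\bn\cdot(\nabla\times\bn),\qquad
 \rd m:=\frac{|\bB(x)|}{2\pi}\,\rd x .
$$
The field line $L(x)$ is parametrized by $\varphi_x'(s)=\bn(\varphi_x(s))$,
$\varphi_x(0)=x$. This flow preserves $m$ because $\bB$ is divergence free. Let
$\ell(x)$ be the minimal period, with $\ell(x)=\infty$ if the line is not closed.
The normal displacement $E(s)\perp\bn$ to an infinitesimally close line solves
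\begin{equation}\label{Jac}
 E'=(E\cdot\nabla)\bn-(\bn'\cdot E)\,\bn ,
\end{equation}
where the prime is the derivative along the line. We call a line {\bf regular} if
it is defined for all $s\in\bR$ and if, in case it is closed, all solutions
$E\perp\bn$ of (\ref{Jac}) are $\ell$-periodic.

\begin{lemma}\label{lem:reg}
Almost every point of $\Omega$ lies on a regular line. Moreover
$|\bB(x)|/\ell(x)\le M$.
\end{lemma}

The proof is in Section \ref{app:lines}. On a closed regular line any nonzero
solution $E$ defines a loop of frames $(E/|E|,\ \bn\times E/|E|,\ \bn)$ in $SO(3)$.
We set $\nu(L)=0$ if this loop is contractible and $\nu(L)=1$ otherwise.

\begin{definition}
The {\bf phase} of a closed regular line $L$ at field strength $b$ is
\begin{equation}\label{theta}
 \theta_b(L):=b\oint_L\bA\cdot\bn\,\rd s-\frac14\oint_Lw\,\rd s+\pi\nu(L).
\end{equation}
The {\bf Dirac operator of the line} acts on $L^2(L,\rd s)$. It is
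$d_L:=i\partial_s-\theta_b(L)/\ell$ if $L$ is a circle of length $\ell$, and
$d_L:=i\partial_s$ if $L\cong\bR$.
\end{definition}

On a closed line, $d_L$ is gauge equivalent to $i\partial_s$ with the condition
$f(s+\ell)=e^{i\theta_b}f(s)$. We usually drop the index $L$. Thus $F(d^2-W)(x,x)$
means the diagonal kernel, on the line through $x$, of a function of $d_L^2-W|_L$.
From the explicit spectrum of $d$ we have, for $e\ge0$ and bounded $W$,
\begin{equation}\label{diag}
 \one(d^2\le e)(x,x)\le\frac{\sqrt e}\pi+\frac1{\ell(x)},\qquad
 \one(d^2-W\le e)(x,x)\le C\Big(1+\frac1{\ell(x)}\Big).
\end{equation}
For the second bound, estimate the projection by $C(d^2+1)^{-1}$.

\subsection{The density matrix functional}

Let $X=(X_L)$ be a family of integral operators on the lines, with a kernel that
is measurable on the set of pairs of points of a common line. Then
\begin{equation}\label{trace}
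 \tau(XX^*):=\int\rd m(x)\int_{L(x)}|X(x,z)|^2\,\rd z=\tau(X^*X).
\end{equation}
To see this, put $z=\varphi_x(s)$ with $|s|<\ell(x)/2$ and use the invariance of $m$.
The functional $\tau$ is Connes' trace \cite{Co} for the foliation by field lines.
It replaces the integral over a cross section when none exists.

\begin{definition}
A {\bf field line density matrix} is a family $\Gamma$ of operators
$0\le\Gamma_L\le1$ on $L^2(L)$ such that $\Gamma^{1/2}$ and $d\,\Gamma^{1/2}$ have
measurable kernels and $\tau(\Gamma)$, $\tau(d\Gamma d)$ are finite. Its density is
$\rho_\Gamma(x):=\frac{|\bB(x)|}{2\pi}\Gamma(x,x)$, and it is zero outside $\Omega$. We define
\begin{align}
 E_b^\DM(\lambda)&:=\inf\Big\{\tau(d\Gamma d)-\int V\rho_\Gamma+D(\rho_\Gamma)\ :\
 \int\rho_\Gamma\le\lambda\Big\},\label{EDM}\\
 \cP_b^\DM(W)&:=\sup_\Gamma\Big\{\int W\rho_\Gamma-\tau(d\Gamma d)\Big\}.\label{PDM}
\end{align}
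\end{definition}

These quantities depend on $b$ only through the phases. For a constant field
(\ref{EDM}) is the functional of \cite{LSY-I}. The densities of all minimizing
sequences in (\ref{EDM}) have the same limit in the Coulomb norm (Lemma
\ref{lem:dual}). We denote it by $\varrho_b^\DM$.

\begin{lemma}\label{lem:DM}
(i) With a universal constant $c$,
\begin{equation}\label{LTlines}
 \cP_b^\DM(W)\le\int\big(cW_+^{3/2}+2\ell^{-1}W_+\big)\,\rd m .
\end{equation}
(ii) Let $W$ be bounded and continuous, with $W_+$ compactly supported. Then
\begin{equation}\label{explicit}
 \cP_b^\DM(W)=\int\frac{|\bB(x)|}{2\pi}\,(d^2-W)_-(x,x)\,\rd x ,
\end{equation}
and the supremum is approached by $\Gamma=\one(d^2-W<-\e)$ as $\e\downarrow0$.
\end{lemma}

This is proved in Section \ref{app:DM}.

\section{Main Theorems}\label{sec:main}

We allow the shape of the field to depend on its strength. Let $b\to\infty$ along
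a sequence. A family $\bB_b$ is {\bf convergent} if all $\bB_b$ satisfy (\ref{M})
and converge locally uniformly to a field $\bB$ that satisfies (\ref{M}). The
convergence then holds in $C^3_{loc}$. A convergent family is {\bf admissible} if

\begin{itemize}
\item either $\bB_b=\bB$ for all $b$, with no further condition on $\bB$,
\item or the closed field lines of $\bB$ fill a set of zero volume.
\end{itemize}

We write $\bpi=-i\nabla+b\bA_b$ and $\D_b=\bsigma\cdot\bpi$. The limit theory of
Section \ref{sec:lines} always refers to $\bB$.

\begin{theorem}[Super-strong fields]\label{thm:super}
Let $\bB_Z$ be an admissible family and $\lambda>0$. As $Z\to\infty$,
\begin{equation}\label{super}
 E\big(\lambda,Z,Z^3\bB_Z(Z\,\cdot)\big)=Z^3\big(E_Z^\DM(\lambda)+o(1)\big).
\end{equation}
If a normalized state with at most $\lambda Z$ electrons has this energy up to
$o(Z^3)$, then its density $\rho$ satisfies
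$D\big(Z^{-4}\rho(\cdot/Z)-\varrho_Z^\DM\big)\to0$.
\end{theorem}

\begin{theorem}[Hyper-strong fields]\label{thm:hyper}
Let $V(x)=|x|^{-1}$ and let $\bB_Z$ be a convergent family with $\bB(0)\ne0$.
Assume that the field line of $\bB$ through the origin is defined for all
$s\in\bR$ and is not closed. Let $\eta=\eta(Z)\to\infty$ at any rate and put
$\Lambda=\ln\eta$. Then, for every $\lambda>0$,
$$
 E\big(\lambda,Z,\eta Z^3\bB_Z(Z\Lambda\,\cdot)\big)
 =Z^3\Lambda^2\big(E^\HS(\lambda)+o(1)\big).
$$
\end{theorem}

Theorem \ref{thm:super} rests on the following one-body result.

\begin{theorem}[Strong field limit of the Pauli operator]\label{thm:one}
Let $\bB_b$ be an admissible family.

(i) For bounded continuous $W$ and $F\in C_c(\bR)$,
\begin{equation}\label{weyl}
 \frac1b\tr F(\D_b^2-W)(x,x)-\frac{|\bB(x)|}{2\pi}F(d^2-W)(x,x)\longrightarrow0
\end{equation}
weakly in $L^{5/3}_{loc}(\bR^3)$. The same holds for the pair $F(\D_b)$, $F(d)$.

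(ii) Let $W=W_0+W_1$, where $W_0\le0$ is bounded and continuous and
$W_1\in L^1\cap L^{5/2}$. Then
\begin{equation}\label{sum}
 \Tr(\D_b^2-W)_-=b\,\big(\cP_b^\DM(W)+o(1)\big).
\end{equation}
\end{theorem}

\begin{corollary}[Density of zero modes]\label{cor}
For an admissible family let $n_b$ be the density of the projection onto
${\rm Ker}\,\D_b$. For every compact $X$ and every $\e>0$,
\begin{equation}\label{zm}
 \frac1b\int_Xn_b\le\frac1{2\pi}\int_X\frac{|\bB|}{\ell}\,
 \one\big(|e^{i\theta_b}-1|<\e\big)+o(1).
\end{equation}
If $\bB_b=\bB$ has compact support, then (\ref{zm}) also holds for $X=\bR^3$,
where the left side is $b^{-1}\dim{\rm Ker}\,\D_b$.
\end{corollary}

The phases cannot be left out of (\ref{super}). Consider the Loss-Yau field
\cite{LY}, with ${\bf e}=(0,0,1)$:
\begin{equation}\label{hopf}
 \bA=\frac{(1-|x|^2){\bf e}+2x_3x+2{\bf e}\times x}{(1+|x|^2)^2},\qquad
 \bB=\frac{4\bA}{1+|x|^2}.
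\end{equation}

\begin{proposition}[Oscillation of the leading term]\label{prop:osc}
Let $V(x)=|x|^{-1}$, let $\bB$ be the field (\ref{hopf}) and let $\lambda>0$ be
small. Then $Z^{-3}E(\lambda,Z,Z^3\bB(Z\,\cdot))$ converges along the even integers
and along the odd integers, and the two limits are different.
\end{proposition}

{\it Remarks.} (i) The length of the atom is $Z^{-1}$ in Theorem \ref{thm:super}
and $(Z\Lambda)^{-1}$ in Theorem \ref{thm:hyper}. Thus the field may vary across
the atom. Slower variation is included, and then the limit field is constant.
For example, the field $Z^3\bB(x)$ gives the energy of \cite{LSY-I} for the constant
field $Z^3\bB(0)$.

(ii) If the closed lines have zero volume, then $E_b^\DM$ and $\cP_b^\DM$ do not
depend on $b$, and (\ref{super}), (\ref{sum}) are limit formulas. By
(\ref{LTlines}) the constant field bound $cb\int|\bB|W_+^{3/2}$ then holds up to $o(b)$.
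In general the length $L_c$ in (\ref{ESLT}) can be replaced, to leading order,
by the period $\ell$.

(iii) For the field (\ref{hopf}), $\frac1{2\pi}\int|\bB|/\ell=\frac12$, and
$\dim{\rm Ker}\,\D_b=\frac{b-1}2$ for odd $b$ \cite{ES-III}. This matches the constant
in (\ref{zm}). No general lower bound is possible, since exact zero modes are
unstable under perturbations.

(iv) We obtain no rates of convergence. In the hyper-strong regime we do not treat
a nucleus at a zero of the field, or on a line that is closed or ends at a zero.

\section{Apriori estimates}\label{sec:apriori}

We treat the Pauli operator and the limit theory in parallel. Let $\cC_b$ be the
set of pairs $(K,\rho)=b^{-1}(\Tr\D_b^2\gamma,\rho_\gamma)$, where $0\le\gamma\le1$
has finite trace and kinetic energy. Let $\cC_b^\DM$ be the set of pairs
$(\tau(d\Gamma d),\rho_\Gamma)$. Both sets are convex and contain $(0,0)$. In analogy
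with (\ref{PDM}),
$$
 \cP_b(W):=\frac1b\Tr(\D_b^2-W)_-=\sup_{(K,\rho)\in\cC_b}\Big\{\int W\rho-K\Big\}.
$$
Multiplying a density matrix on both sides by a smooth function $0\le\chi\le1$ turns
$(K,\rho)$ into a pair $(K_\chi,\chi^2\rho)$ of the same set, with
\begin{equation}\label{loc}
 K_\chi^{1/2}\le K^{1/2}+\|\nabla\chi\|_\infty\|\rho\|_1^{1/2}.
\end{equation}
The next three lemmas hold for any convergent family. They are proved in Section
\ref{app:apriori}.

\begin{lemma}\label{lem:LT}
For $b\ge1$, both $\cP_b(W)$ and $\cP_b^\DM(W)$ are at most $C\int(W_++W_+^{5/2})$.
All pairs in $\cC_b$ and $\cC_b^\DM$ satisfy
\begin{equation}\label{53}
 \int\rho^{5/3}\le C\Big(K+\int\rho\Big).
\end{equation}
If $X\subset\bR^3\setminus\Omega$ is compact, then $\cP_b(t\one_X)\to0$ for every
$t>0$.
\end{lemma}

\begin{lemma}\label{lem:local}
Let $W$ be bounded and $0\le\gamma_b\le\one(\D_b^2-W\le e)$. For real
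$\chi\in C_c^\infty$,
$$
 \Tr(\D_b^2+1)\chi\gamma_b\chi\le Cb ,
$$
where $C$ depends only on $M,\chi,e$ and $\|W\|_\infty$. The densities
$\rho_{\gamma_b}/b$ are bounded in $L^{5/3}_{loc}$. They tend to zero in $L^1(X)$ for
compact $X\subset\bR^3\setminus\Omega$.
\end{lemma}

The third lemma is a version of the anisotropic energy estimate of \cite{ES-IV}.

\begin{lemma}\label{lem:aniso}
Let $u\in H^1$ be supported in a fixed compact subset of $\Omega$. Put
$\bn_b=\bB_b/|\bB_b|$ and $u_\pm=\frac12(1\pm\bsigma\cdot\bn_b)u$. For large $b$,
\begin{equation}\label{aniso}
 b\|u_+\|^2+\|\bn_b\cdot\bpi u\|^2+b^{-1}\|\bpi u\|^2\le
 C\big(\|\D_bu\|^2+\|u\|^2\big).
\end{equation}
\end{lemma}

\section{Super-strong regime: proof of Theorem \ref{thm:super}}\label{sec:super}

In this section we assume Theorem \ref{thm:one} (ii) and set $b=Z$. Let
$$
 \cE(K,\rho):=K-\int V\rho+D(\rho).
$$
For any $\varrho\in L^1\cap L^{5/3}$ and $\mu\ge0$, the potential
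$\Phi=V-\varrho*|x|^{-1}-\mu$ satisfies
\begin{equation}\label{square}
 \cE(K,\rho)+\mu\int\rho=K-\int\Phi\rho-D(\varrho)+D(\rho-\varrho).
\end{equation}
We also have, for $t>0$,
\begin{equation}\label{Vrho}
 \int V\rho\le\|V\one(V>t)\|_{5/2}\|\rho\|_{5/3}+t\|\rho\|_1 .
\end{equation}
By (\ref{53}), upper bounds on $\cE$ and $\int\rho$ therefore give bounds on $K$ and
$\|\rho\|_{5/3}$ that are uniform in $Z$.

\begin{lemma}\label{lem:dual}
Let $(\cC,\cP)$ be either $(\cC_Z,\cP_Z)$ or $(\cC_Z^\DM,\cP_Z^\DM)$. Let
$E=E(\lambda)$ be the infimum of $\cE$ on $\cC$ under the constraint
$\int\rho\le\lambda$. The densities of all minimizing sequences converge in the Coulomb
norm to the same $\varrho$. There is $\mu\ge0$ such that
$\Phi=V-\varrho*|x|^{-1}-\mu$ satisfies
\begin{equation}\label{dual}
 \cP(\Phi)\le-E-\mu\lambda-D(\varrho).
\end{equation}
As $Z$ varies, the continuous functions $V-\Phi$ form a precompact set in the
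supremum norm.
\end{lemma}

\begin{proof}
The function $E(\cdot)$ is convex and nonincreasing, and $E(0)=0$. Let $-\mu$ be a
subgradient at $\lambda$. Then $0\le\mu\le-E/\lambda\le C$, and
$\cE_\mu:=\cE+\mu(\int\rho-\lambda)\ge E$ on all of $\cC$. Let $p_j=(K_j,\varrho_j)$
be a minimizing sequence, so that $\cE_\mu(p_j)\to E$. For $p=(K,\rho)\in\cC$ and $0<t<1$,
$$
 E\le\cE_\mu\big((1-t)p_j+tp\big)=(1-t)\cE_\mu(p_j)+t\cE_\mu(p)-t(1-t)D(\rho-\varrho_j).
$$
With $p=p_k$ this shows that $\varrho_j$ is a Cauchy sequence. Its limit $\varrho\ge0$
is also a weak limit in $L^{5/3}$, and it is bounded in $L^1\cap L^{5/3}$ uniformly
in $Z$. Letting $j\to\infty$ and then $t\to0$ gives
\begin{equation}\label{coerc}
 \cE_\mu(K,\rho)\ge E+D(\rho-\varrho)\qquad\mbox{on }\cC .
\end{equation}
This proves the uniqueness of $\varrho$ and, by (\ref{square}), the bound (\ref{dual}).

Let $\chi_R=1$ for $|x|\le R$, $\chi_R=0$ for $|x|\ge2R$ and $|\nabla\chi_R|\le2/R$.
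For large $R$, localizing $p_j$ as in (\ref{loc}) raises $\cE_\mu$ by at most $C/R$.
Hence (\ref{coerc}) gives $D((1-\chi_R^2)\varrho)\le C/R$. By the Sobolev
inequality, the Coulomb potential of $(1-\chi_R^2)\varrho$ tends to zero in $L^6$ as
$R\to\infty$, uniformly in $Z$. The potentials of a bounded subset of
$L^1\cap L^{5/3}$ are bounded and uniformly equicontinuous, so this convergence also
holds in $L^\infty$. For fixed $R$ the potentials of $\chi_R^2\varrho$ decay uniformly
at infinity, and the Arzel\`a-Ascoli theorem completes the proof.
\end{proof}

We now compare the two sets. Apply the lemma to one of them, and denote the objects
of the other by a prime. Pass to a subsequence along which
$\Phi-\Phi_\infty\to0$ uniformly. For $\e>0$ the function $\Phi_\infty-\e$ is
allowed in Theorem \ref{thm:one} (ii), with $W_1=(V-\e)_+$. For large $Z$ we get
$$
 \cP'(\Phi-2\e)\le\cP'(\Phi_\infty-\e)=\cP(\Phi_\infty-\e)+o(1)\le\cP(\Phi)+o(1).
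$$
Combine this with (\ref{square}) and (\ref{dual}). Since $\e$ is arbitrary, and every
subsequence has a further subsequence of this kind,
\begin{equation}\label{compare}
 \cE(K,\rho)\ge E+D(\rho-\varrho)-o(1)
\end{equation}
uniformly for $(K,\rho)\in\cC'$ with $\int\rho\le\lambda$. The roles of the two sets
can be exchanged, so the two infima differ by $o(1)$.

The scaling $x\mapsto x/Z$ turns $Z^{-3}H_N$ into
$$
 \frac1Z\sum_i\big(\D_{Z,i}^2-V(x_i)\big)+\frac1{Z^2}\sum_{i<j}\frac1{|x_i-x_j|}.
$$
The one-body density matrix $\gamma$ of a fermionic state gives a pair
$(K,\rho)\in\cC_Z$. By the Lieb-Oxford inequality \cite{LO}, the expectation of
$\sum_{i<j}|x_i-x_j|^{-1}$ is at least $D(\rho_\gamma)-1.68\int\rho_\gamma^{4/3}$.
By (\ref{53}) the scaled energy is thus at least $\cE(K,\rho)-CZ^{-2/3}(K+1)$. For
states of low energy $K$ is bounded. Now (\ref{compare}), with $\cC'=\cC_Z$, gives
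the lower bound in (\ref{super}) and the convergence of the densities.

For the upper bound we use Lieb's variational principle \cite{L}. If
$0\le\gamma\le1$ has integer trace $N$, then there is a mixed $N$-fermion state with
one-body density matrix $\gamma$ and Coulomb repulsion at most $D(\rho_\gamma)$.
Take an almost minimizing $\gamma$ for $\cC_Z$ and multiply it by a number in $[0,1]$ that
lowers its trace to the nearest integer below. This does not increase $K$ or $D(\rho)$.
It removes mass at most $1/Z$ from $\rho$, so $\int V\rho$ changes by $o(1)$, by
(\ref{Vrho}). This proves Theorem \ref{thm:super}. \qed

\section{Eigenvalue sums and zero modes: proof of Theorem \ref{thm:one} (ii)
and Corollary \ref{cor}}\label{sec:sum}

In this section we assume the local Weyl law, Theorem \ref{thm:one} (i).

\begin{proof}[Proof of Theorem \ref{thm:one} (ii)]
The maps $W_1\mapsto\cP_b(W_0+W_1)$ and $W_1\mapsto\cP_b^\DM(W_0+W_1)$ are convex and
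nonnegative. By Lemma \ref{lem:LT} they are bounded on bounded subsets of
$L^1\cap L^{5/2}$, uniformly in $b$. Hence they are uniformly Lipschitz on such sets,
and we may assume that $W_1\in C_c$.

Put $W^t=tW_+-W_-$. The function $t\mapsto\cP_b(W^t)$ is convex and vanishes at $t=0$.
The trial states $\one(\D_b^2-W^t<-\e)$, $\e\downarrow0$, show that
$b^{-1}\int W_+\tr\one(\D_b^2-W^t<0)(x,x)$ is a subgradient at $t$. By Lemma
\ref{lem:DM} (ii) the same argument applies in the limit theory. With $h_t=d^2-W^t$,
\begin{align*}
 \cP_b(W)&=\frac1b\int_0^1\!\rd t\int W_+(x)\tr\one(\D_b^2-W^t<0)(x,x)\,\rd x,\\
 \cP_b^\DM(W)&=\int_0^1\!\rd t\int W_+(x)\,\one(h_t<0)(x,x)\,\rd m(x).
\end{align*}
Enclose $\one_{(-\infty,0)}$ between two continuous functions whose difference is
$F_\e(e)=(1-|e|/\e)_+$. We may apply (\ref{weyl}) to them, because the operators are
bounded below by $-\|W\|_\infty$. Lemma \ref{lem:local}, (\ref{diag}) and
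$|\bB|/\ell\le M$ justify dominated convergence in $t$. We obtain
\begin{equation}\label{dini}
 \limsup_{b\to\infty}|\cP_b(W)-\cP_b^\DM(W)|\le
 \int W_+(x)\,\sup_\theta\int_0^1F_\e(h_t)(x,x)\,\rd t\ \rd m(x).
\end{equation}
The supremum is over all values of the phase, and it is absent on non-closed lines.

Fix $x$ with $W_+(x)>0$, and fix the phase. As $\e\downarrow0$, $F_\e(h_t)(x,x)$
decreases to the density of ${\rm Ker}\,h_t$ at $x$. Suppose that $h_tu=0$ and
$h_{t'}u'=0$ with $t\ne t'$. Then $\langle u,W_+u'\rangle=0$. Since $L^2(L)$ is
separable, that density can be nonzero only for countably many $t$. Hence the inner
integral in (\ref{dini}) decreases to zero. It is continuous and periodic in $\theta$, so
the convergence is uniform in $\theta$ by Dini's theorem. Dominated convergence in $x$
completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
With $F_\delta$ as above, $n_b(x)\le\tr F_\delta(\D_b)(x,x)$. By (\ref{diag}),
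$F_\delta(d)(x,x)\le\delta+\ell^{-1}$. Moreover $F_\delta(d)=0$ on lines with
$|e^{i\theta_b}-1|\ge\e$ and $\ell<\e/\delta$. Thus
$$
 F_\delta(d)(x,x)\le\delta+\delta/\e+\ell^{-1}\one\big(|e^{i\theta_b}-1|<\e\big),
$$
and (\ref{zm}) follows from Theorem \ref{thm:one} (i) as $\delta\to0$.

If $\bB=0$ for $|x|>R$, then in a suitable gauge a zero mode is harmonic and square
integrable in this region. Its expansion in spherical harmonics contains only the powers
$|x|^{-k}$ with $k\ge2$. Therefore $\int_{|x|>R}n_b\le2\int_{R<|x|<2R}n_b=o(b)$.
\end{proof}

\section{Cylindrical geometry along a field line}\label{sec:cyl}

In this section all objects refer to one field satisfying (\ref{M}). We fix a field line
$\varphi(s)$ and work either on a compact embedded arc of it or on a whole closed regular
line. The constants depend only on $M$, on the length of the arc, on a lower bound
for $|\bB|$ along it, and on the initial vectors $E_j(0)$. We assume that $b$ is so
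large that the coordinates below are injective for $|y|\le b^{-1/4}$.

\subsection{Coordinates and gauge}

Let $E_1,E_2\perp\bn$ solve (\ref{Jac}), and write
$E_j'=\sum_ia_{ij}E_i-k_j\bn$. We have
$a_{11}+a_{22}={\rm div}\,\bn=-(\ln|\bB|)'$. Hence $\bB\cdot(E_1\times E_2)$ is constant, and
we normalize it to be 1. Define
$$
 \Psi(y,s):=\varphi(s)+y_1E_1(s)+y_2E_2(s).
$$
Vector fields without an argument are evaluated at $\varphi(s)$. By (\ref{Jac}),
\begin{equation}\label{ds}
 \partial_s\Psi=(1-k\cdot y)\bn+\sum_{i,j}a_{ij}y_jE_i=(1-k\cdot y)\,\bn(\Psi)+O(|y|^2).
\end{equation}
The Jacobian of $\Psi$ is $J=(1-k\cdot y)/|\bB|$. By (\ref{ds}), the pullback of the
magnetic 2-form is $(1+l(s)\cdot y)\,\rd y_1\wedge\rd y_2+O(|y|^2)$ for some $l\in C^1$.

Let $\phi(y,s)$ be the integral of $\bA$ along the line from $\varphi(0)$ to
$\varphi(s)$ and then along the segment to $\Psi(y,s)$. The radial Poincar\'e formula gives
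\begin{equation}\label{gauge}
 \Psi^*(\bA\cdot\rd x)-\rd\phi=\Big(\frac12+\frac{l\cdot y}3+O(|y|^2)\Big)
 (y_1\rd y_2-y_2\rd y_1)+O(|y|^3)\,\rd s .
\end{equation}
Let $\pi_1,\pi_2,\pi_s$ be the magnetic momenta in these coordinates, and let $E^1,E^2$
be the basis of $\bn^\perp$ dual to $E_1,E_2$. Then
\begin{equation}\label{Dcoord}
 \D_b=\sum_i(\bsigma\cdot E^i)\pi_i+\frac{\bsigma\cdot\bn}{1-k\cdot y}
 \Big(\pi_s-\sum_{i,j}a_{ij}y_j\pi_i\Big).
\end{equation}

Put $e_1=E_1/|E_1|$, $e_2=\bn\times e_1$, $e_3=\bn$, and write
$$
 E_1=\alpha e_1,\qquad E_2=\alpha(\kappa_1e_1+\kappa_2e_2),\qquad
 \alpha^2\kappa_2|\bB|=1 .
$$
Choose a continuous $U(s)\in SU(2)$ with $U\sigma^kU^*=\bsigma\cdot e_k$. With
$Y=\sqrt b\,y$ we define
\begin{equation}\label{T}
 (T_bu)(Y,s):=\sqrt{J/b}\ \exp\Big(ib\phi-\frac i4\int_0^sw\Big)\,U(s)^*u(\Psi(y,s))
\end{equation}
for $|Y|<b^{1/4}$, and $T_bu:=0$ otherwise. This map is isometric from spinors
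on the tube into $L^2(\rd Y\rd s)$. On a closed regular line
$U(s+\ell)=(-1)^\nu U(s)$, and therefore
\begin{equation}\label{quasi}
 (T_bu)(Y,s+\ell)=e^{i\theta_b}(T_bu)(Y,s).
\end{equation}
It follows from (\ref{ds}) and (\ref{gauge}) that, for bounded $Y$,
\begin{equation}\label{grad}
 |T_bu|^2+|\nabla_{Y,s}T_bu|^2\le\frac Cb
 \Big(|u|^2+b^{-1}|\bpi u|^2+|\bn(x)\cdot\bpi u|^2\Big)\Big|_{x=\Psi(y,s)} .
\end{equation}

Let $\Pi_1=-i\partial_{Y_1}-Y_2/2$ and $\Pi_2=-i\partial_{Y_2}+Y_1/2$. Inserting
(\ref{gauge}) and (\ref{T}) into (\ref{Dcoord}), we find inside the tube
\begin{equation}\label{expand}
 T_b\D_bT_b^*=\sqrt b\,\D^{(0)}+\D^{(1)}+b^{-1/2}{\cal R}_b ,
\end{equation}
where
\begin{gather*}
 \D^{(0)}=\begin{pmatrix}0&{\cal A}_s\\{\cal A}_s^*&0\end{pmatrix},\qquad
 {\cal A}_s=\frac{(\kappa_2+i\kappa_1)\Pi_1-i\Pi_2}{\alpha\kappa_2},\\
 \D^{(1)}=\sigma^3\Big(-i\partial_s+\frac w4-iU^*U'-Q\Big)+{\cal M},\qquad
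 Q=\frac12\sum_{i,j}a_{ij}(Y_j\Pi_i+\Pi_iY_j).
\end{gather*}
The symmetrization in $Q$ comes from the $s$-derivative of $J$. The matrix ${\cal M}$ is
off-diagonal, and its entries are quadratic polynomials in $Y$ with $C^1$ coefficients.
The remainder ${\cal R}_b$ is a first order differential operator with coefficients
bounded by $C(1+|Y|)^3$.

\subsection{The lowest Landau level}

The operators $\widetilde\Pi_1=Y_1-\Pi_2$ and $\widetilde\Pi_2=Y_2+\Pi_1$ commute with
$\Pi_1,\Pi_2$, and $[\widetilde\Pi_1,\widetilde\Pi_2]=-[\Pi_1,\Pi_2]=i$. A metaplectic
transformation therefore identifies $L^2(\bR^2_Y)$ with $L^2(\bR_q)\otimes L^2(\bR)$ in
such a way that $\Pi_1=q$, $\Pi_2=i\partial_q$, and the $\widetilde\Pi_j$ act on the second
factor. It preserves the Schwartz space. The operator ${\cal A}_s^*$ is injective, and
${\cal A}_s$ is the annihilation operator of the normalized Gaussian
$$
 \xi_s(q)=(\kappa_2/\pi)^{1/4}\exp\big(-(\kappa_2+i\kappa_1)q^2/2\big).
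$$
Thus the kernel of $\D^{(0)}$ is the range of the isometry
$$
 \iota(f\otimes\zeta):=f(s)\,(\xi_s\otimes\zeta)(Y)\binom01,\qquad
 f\in L^2(\rd s),\quad\zeta\in L^2(\bR).
$$
After an area preserving linear change of $Y$, the projection
$|\xi_s\rangle\langle\xi_s|\otimes1$ becomes the lowest Landau projection for the unit
field. Its diagonal kernel is therefore $1/2\pi$.

\begin{lemma}\label{lem:eff}
For smooth $f$ and Schwartz $\zeta$ we have
$\iota^*\D^{(1)}\iota(f\otimes\zeta)=if'\otimes\zeta$.
\end{lemma}

\begin{proof}
Only the lower right entry of $\D^{(1)}$ contributes. For $-iU^*U'$ this entry is
$\frac12e_1'\cdot e_2$. Gaussian integration gives
$$
 \langle\xi_s,-i\partial_s\xi_s\rangle=-\frac{\kappa_1'}{4\kappa_2},\qquad
 \langle\xi_s,\Pi_i\xi_s\rangle=0,\qquad
 {\rm Re}\,\langle\Pi_i\xi_s,\Pi_j\xi_s\rangle=\frac{|\bB|}2E_i\cdot E_j .
$$
By (\ref{Jac}) and $|\bB|\,E_1\times E_2=\bn$,
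$$
 w=|\bB|\,(E_1'\cdot E_2-E_2'\cdot E_1)=2e_1'\cdot e_2-\frac{\kappa_1'}{\kappa_2}.
$$
Insert $Y_1=\widetilde\Pi_1+\Pi_2$ and $Y_2=\widetilde\Pi_2-\Pi_1$ into $Q$. Its partial
expectation in $\xi_s$ is then the number
$\frac{|\bB|}2(E_1'\cdot E_2-E_2'\cdot E_1)=\frac w2$. The terms without a derivative of
$f$ add up to
$$
 \frac w4+\Big(\frac12e_1'\cdot e_2-\frac{\kappa_1'}{4\kappa_2}\Big)-\frac w2=0 .
$$
Since $\sigma^3=-1$ on the range of $\iota$, the lemma follows.
\end{proof}

\subsection{Gaussian beams}

The following is a construction of Gaussian beam type (cf.\ \cite{R}).

\begin{proposition}\label{prop:beam}
Let $\zeta$ be a Schwartz function and let $f$ be smooth. On an arc assume that $f$ is
supported in its interior. On a closed regular line assume that
$f(s+\ell)=e^{i\theta_b}f(s)$. Then there is a $C^1$ spinor $G$, compactly supported in
the tube over ${\rm supp}\,f$, such that for every $p$
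\begin{equation}\label{beam}
 |T_bG-\iota(f\otimes\zeta)|+|T_b\D_bG-\iota(if'\otimes\zeta)|\le
 C_{p,\zeta}\|f\|_{C^2}\,b^{-1/2}(1+|Y|)^{-p}.
\end{equation}
\end{proposition}

\begin{proof}
Let $g_0=\iota(f\otimes\zeta)$. The components of $(1-\iota\iota^*)\D^{(1)}g_0$ are finite
sums of terms $c(s)\,q^k\xi_s\otimes\widetilde\zeta$, with $k\le2$, $c\in C^1$ and Schwartz
functions $\widetilde\zeta$. Consider the span of $q^k\xi_s\binom10$, $k\le2$, and
$q^k\xi_s\binom01$, $k\le3$. The operator $\D^{(0)}$ acts on it as a Hermitian matrix whose kernel is
spanned by $\xi_s\binom01$. Hence the equation
$$
 \D^{(0)}g_1=-(1-\iota\iota^*)\D^{(1)}g_0,\qquad\iota^*g_1=0,
$$
has a unique solution. It is a $C^1$ function of $s$ with values in the Schwartz space,
and on a closed line it satisfies (\ref{quasi}). Multiply $g_0+b^{-1/2}g_1$ by a smooth
cutoff to $|Y|<b^{1/4}$ and let $G$ be the image under $T_b^*$. The cutoff errors are smaller
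than any power of $b^{-1}$. Now (\ref{beam}) follows from (\ref{expand}) and Lemma
\ref{lem:eff}.
\end{proof}

\section{Local Weyl law: proof of Theorem \ref{thm:one} (i)}\label{sec:weyl}

We may assume that $0\le F\le1$. Let $(\gamma_b,\Gamma)$ denote either
$(F(\D_b^2-W),F(d^2-W))$ or $(F(\D_b),F(d))$.

\subsection{The limit in one tube}

Fix a point $x$ on a regular line of $\bB$. Apply Section \ref{sec:cyl} to the line of
$\bB_b$ through $x$, with convergent initial vectors $E_j(0)$. The coefficients of
$\D^{(0)}$ and $\iota$ converge, locally uniformly in $s$, to those of the limit field.
From now on these two symbols denote the limits.

If the line is closed, put $I=(-\ell/2,\ell/2)$. We only need this case when
$\bB_b=\bB$. We pass to a subsequence with $\theta_b\to\theta$ modulo $2\pi$, and we
realize $d$ as $i\partial_s$ with the boundary phase $e^{i\theta}$.

If the line is not closed, put $I=\bR$. Every compact arc of it is embedded. We can
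therefore define $T_b$ for $|s|<S_b$, where $S_b\to\infty$ so slowly that the coordinates
stay injective, and extend $T_bu$ by zero.

In both cases $T_b$ is a partial isometry from $L^2(\bR^3;\bC^2)$ to
${\cal H}=L^2(\bR^2\times I;\bC^2)$, and $T_bT_b^*\to1$ strongly.

\begin{proposition}\label{prop:tube}
$T_b\gamma_bT_b^*\to\iota(\Gamma\otimes1)\iota^*$ strongly on ${\cal H}$.
\end{proposition}

\begin{proof}
Let $g\in{\cal H}$, $z=\pm i$ and $u_b=(\D_b-z)^{-1}T_b^*g$. Let $v$ be a weak limit point
of $T_bu_b$. For $\psi\in C_c^\infty(\bR^2\times I)$, (\ref{expand}) gives
$$
 \langle\D^{(0)}\psi,v\rangle=\lim b^{-1/2}\langle T_b^*\psi,\D_bu_b\rangle=0 .
$$
Hence $v=\iota\widetilde v$ for some $\widetilde v$. Next take the beam $G$ of Proposition
\ref{prop:beam}. On a closed line we use the profile $e^{i(\theta_b-\theta)s/\ell}f(s)$,
where $f$ has the boundary phase $e^{i\theta}$ and $\theta_b-\theta\to0$. The identity
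$\langle(\D_b-\bar z)G,u_b\rangle=\langle T_bG,g\rangle$ becomes in the limit
$$
 \langle(d-\bar z)f\otimes\zeta,\widetilde v\rangle=\langle f\otimes\zeta,\iota^*g\rangle .
$$
The profiles $f$ form a core for $d$. Thus $v=\iota((d-z)^{-1}\otimes1)\iota^*g$, and
$T_bu_b$ converges weakly. No mass is lost outside the tube, because
$$
 \|u_b\|^2=\frac{{\rm Im}\,\langle g,T_bu_b\rangle}{{\rm Im}\,z}\longrightarrow
 \frac{{\rm Im}\,\langle g,v\rangle}{{\rm Im}\,z}=\|v\|^2 .
$$
It follows that $\|u_b-T_b^*v\|\to0$.

For uniformly bounded operators $X_b$, write $X_b\leadsto X$ if
$\|X_bT_b^*g-T_b^*Xg\|\to0$ for all $g$. This relation is preserved by sums, products and
uniform norm approximation. We have proved it for the two resolvents. By the
Stone-Weierstrass theorem, $\widetilde F(\D_b)\leadsto\iota(\widetilde F(d)\otimes1)\iota^*$ for
every continuous $\widetilde F$ that vanishes at infinity.

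By dominated convergence $W\leadsto W(\varphi_x(s))$, and this multiplication operator
commutes with $\iota$. For $t>\|W\|_\infty$ the Neumann series now gives
$$
 (\D_b^2-W+t)^{-1}\leadsto\iota\big((d^2-W+t)^{-1}\otimes1\big)\iota^* .
$$
A second application of the Stone-Weierstrass theorem completes the proof.
\end{proof}

\subsection{Averaging over the tubes}

Both terms in (\ref{weyl}) are bounded in $L^{5/3}_{loc}$. The complement of $\Omega$
contributes nothing, by Lemma \ref{lem:local}. It is therefore enough to test
(\ref{weyl}) with a continuous function $\chi$ supported in a small flow box in $\Omega$.

More precisely, let $\Sigma$ be an open planar disc, and let $3\Sigma$ be the concentric disc of
three times the radius. Assume that the normal component $B_\Sigma$ of $\bB$ is positive on the
closure of $3\Sigma$, and that $(\omega,t)\mapsto\varphi_\omega(t)$ embeds the closure of
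$3\Sigma\times(-3\delta,3\delta)$. Let $\chi$ be supported in the image of
$\Sigma\times(-\delta,\delta)$. For large $b$ the same holds for the flow of $\bB_b$.

For $x\in\Sigma$ and $k=1,2$, let $\cT_b^k(x)$ be the image of
$\{|\omega-x|<kb^{-1/2},\ |t|<k\delta\}$ under the flow of $\bB_b$. Define
$$
 p_b(x):=\frac1\pi\int_{\cT_b^1(x)}\chi\rho_{\gamma_b},\qquad
 p_b^\DM(x):=\frac{B_\Sigma(x)}{2\pi}\int_{-\delta}^\delta
 \chi(\varphi_x(s))\,\Gamma(\varphi_x(s),\varphi_x(s))\,\rd s .
$$
By Fubini's theorem, $\int_\Sigma(p_b-p_b^\DM)$ is exactly the integral of the
left side of (\ref{weyl}) against $\chi$. The functions $p_b^\DM$ are uniformly bounded. The functions
$p_b$ are bounded in $L^{5/3}(\Sigma)$, by Jensen's inequality and Lemma \ref{lem:local}.
It thus suffices to show that $p_b-p_b^\DM\to0$ in measure.

Write $\gamma_b=\sum_j|u_j\rangle\langle u_j|$ and define the energy of a tube by
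$$
 e_b(x):=\sum_j\int_{\cT_b^2(x)}\big(|u_j|^2+b^{-1}|\bpi u_j|^2+|\bn_b\cdot\bpi u_j|^2\big).
$$
Lemmas \ref{lem:local} and \ref{lem:aniso} give $\int_\Sigma e_b\le C$. Hence the set
$\{e_b>R\}$ has measure at most $C/R$. By Lemma \ref{lem:reg} and admissibility,
Proposition \ref{prop:tube} applies to almost every $x\in\Sigma$. It remains to prove, for
such an $x$, that $p_b(x)-p_b^\DM(x)\to0$ along any subsequence on which $e_b(x)$ is bounded.
On a closed line we may also assume that the phase converges. Then $p_b^\DM(x)$ converges to its
value at the limiting phase.

In the coordinates of Section \ref{sec:cyl}, a point $\varphi_\omega(t)$ of $\cT_b^2(x)$ has
$$
 s=t+o(1),\qquad Y=\sqrt b\,{\cal N}(\omega-x)+o(1),
$$
with a fixed linear map ${\cal N}$. This follows from Taylor's formula, since the $E_j$ are the
normal components of the linearized flow. Comparing the two expressions
$B_\Sigma\,\rd\omega$ and $\rd y_1\rd y_2$ for the flux gives $|\det{\cal N}|=B_\Sigma(x)$.
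The tubes therefore converge to two nested cylinders, and the smaller one has a cross section
of area $\pi B_\Sigma(x)$.

Let $\vartheta$ be a smooth cutoff, supported in the larger cylinder and equal to 1 near the closure of the
smaller one. By (\ref{grad}),
$$
 \Tr(1-\Delta_{Y,s})\,\vartheta T_b\gamma_bT_b^*\vartheta\le Ce_b(x)\le C .
$$
The Dirichlet Laplacian of a bounded cylinder has compact resolvent, so the positive operators
$\vartheta T_b\gamma_bT_b^*\vartheta$ are precompact in the trace norm. By Proposition
\ref{prop:tube} they converge in that norm to $\vartheta\,\iota(\Gamma\otimes1)\iota^*\vartheta$.
Their densities thus converge in $L^1(\rd Y\rd s)$ to
$\vartheta^2\,\Gamma(\varphi_x(s),\varphi_x(s))/2\pi$. Integrating against $\chi$ over the smaller tube
gives $p_b(x)-p_b^\DM(x)\to0$. This completes the proof of Theorem \ref{thm:one}. \qed

\section{Hyper-strong regime: proof of Theorem \ref{thm:hyper}}\label{sec:hyper}

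Put $b=Z\eta/\Lambda^2$. The scaling $x\mapsto x/(Z\Lambda)$ turns
$Z^{-3}\Lambda^{-2}H_N$ into
\begin{equation}\label{Hhs}
 \frac1Z\sum_i\Big(\D_{b,i}^2-\frac1{\Lambda|x_i|}\Big)
 +\frac1{Z^2\Lambda}\sum_{i<j}\frac1{|x_i-x_j|},
\end{equation}
where $\D_b$ has the field $b\bB_Z$. A tube with about $Z$ flux quanta has the radius
$$
 r:=\sqrt{Z/b}=\Lambda\eta^{-1/2},\qquad\mbox{and}\qquad
 \frac2\Lambda\int_r^{1/\Lambda}\frac{\rd t}t\to1 .
$$
We write ${\rm Av}$ for the average over $t\in[r,1/\Lambda]$ with respect to $\rd t/t$.

Fix a large $S$. We use the flow of $\bB_Z$ to define coordinates $x=\varphi_\omega(s)$, where
$\omega\perp\bB_Z(0)$, $|\omega|<4\delta$ and $|s|<2S$. By the assumption on the line through the
origin, they are injective and uniformly $C^2$ for some $\delta=\delta(S)>0$ and all large $Z$.
Their differential at the origin is an isometry. We denote their Jacobian by $J$.

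\subsection{Lower bound}

Take a state with $N\le\lambda Z$ electrons whose energy (\ref{Hhs}) is at most 1. Let $\gamma$ be its
one-body density matrix, $\rho=\rho_\gamma/Z$ and $K=Z^{-1}\Tr\D_b^2\gamma$. For $t\le\delta$ let
$0\le\chi_t(\omega)\le1$ be smooth, with $\chi_t=1$ for $|\omega|\le t$, $\chi_t=0$ for
$|\omega|\ge2t$ and $|\nabla\chi_t|\le2/t$. The linear density in the tube of radius $t$ is
$$
 \bar\rho_t(s):=\int\chi_t\,\rho\,J\,\rd\omega,\qquad|s|\le S .
$$
We will bound the energy from below by the functional (\ref{HS}) of $\sqrt{\bar\rho_t}$,
averaged over $t$.

\medskip
{\it Step 1: Apriori bounds.} For any spinor,
$\big|\partial_s|u|\big|\le|\bn_Z\cdot\bpi u|$. Lemma \ref{lem:aniso}, applied after a fixed cutoff,
and the Schwarz inequality give
\begin{equation}\label{H1}
 \|\sqrt{\bar\rho_t}\|_{H^1(-S,S)}^2\le C(K+1),\qquad\sup\bar\rho_t\le C(K+1)^{1/2}.
\end{equation}
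The second bound uses $\int\bar\rho_t\le\lambda$. For thin tubes the Pauli principle gives more:
\begin{equation}\label{pauli}
 \sup\bar\rho_t\le C(t/r)^{1/2}(K+1)^{3/4}.
\end{equation}
To prove this, cut $\gamma$ off inside the box and transport it unitarily to the variables
$(Y,s)=(\sqrt b\,\omega,s)$. Call the result $\widetilde\gamma$. Let ${\cal L}$ be the Euclidean
magnetic Laplacian in $(Y,s)\in\bR^3$, with the pulled back vector potential extended arbitrarily.
Then $\Tr{\cal L}\widetilde\gamma\le CZ(K+1)$ by Lemma \ref{lem:aniso}. The diamagnetic inequality
bounds the density of $\one({\cal L}\le e)$ by $Ce^{3/2}$. For $v$ in the range of
$\one({\cal L}>e)$ and any $s$,
$$
 \int|v(Y,s)|^2\,\rd Y\le\|v\|\,\big\|\partial_s|v|\big\|\le e^{-1/2}\langle v,{\cal L}v\rangle .
$$
Splitting the eigenfunctions of $\widetilde\gamma$ at the energy $e$ thus gives
$Z\bar\rho_t\le Cbt^2e^{3/2}+Ce^{-1/2}Z(K+1)$. The choice $e=(K+1)^{1/2}r/t$ proves (\ref{pauli}).

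\medskip
{\it Step 2: Attraction.} We use
\begin{equation}\label{layer}
 \frac1{|x|}=\int_0^\infty\one(|x|<t)\,\frac{\rd t}{t^2}.
\end{equation}
For $t\le1/\Lambda$ the ball $|x|<t$ lies in the set $|\omega|,|s|<(1+C/\Lambda)t$. In
$\int\rho/|x|$, the radii $t\le r$ contribute at most $C(K+1)^{3/4}$ by (\ref{pauli}). The radii
$t\ge1/(2\Lambda)$ contribute at most $C(K+1)^{1/2}\ln\Lambda$ by (\ref{H1}). Therefore
$$
 \frac1\Lambda\int\frac\rho{|x|}\le(1+o(1))\,{\rm Av}\Big(\frac1{2t}\int_{-t}^t\bar\rho_t\Big)
 +o(1)(K+1)^{3/4}.
$$
The right side is at most $C(K+1)^{3/4}$, so $K\le C$. One value of $S$ suffices for this
conclusion, so the bound on $K$ does not depend on $S$. By (\ref{H1}) the $\bar\rho_t$ are now
uniformly H\"older continuous, and
\begin{equation}\label{attr}
 \frac1\Lambda\int\frac\rho{|x|}\le{\rm Av}\,\bar\rho_t(0)+o(1).
\end{equation}

{\it Step 3: Repulsion.} Choose $\vartheta\in C_c^\infty(-S,S)$ with $0\le\vartheta\le1$,
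$\vartheta(0)=1$ and $|\vartheta'|\le2/S$. Put $a_t(x)=\chi_t(\omega)\vartheta(s)^2$. Two points in
the support of $a_t$ satisfy $|x-x'|\le|s-s'|+Ct$. Hence
\begin{equation}\label{pair}
 \frac1{|x-x'|}\ge\int_r^{1/\Lambda}a_t(x)a_t(x')\,\one\big(|s-s'|<\sqrt\Lambda\,t\big)\,
 \frac{\rd t}{(\sqrt\Lambda+C)t^2},
\end{equation}
because the integrand vanishes unless $(\sqrt\Lambda+C)t>|x-x'|$. Let $g_t(v)$ be the expectation of
$$
 Z^{-2}\sum_{i\ne j}a_t(x_i)a_t(x_j)\,\delta(s_i-s_j-v).
$$
Differentiating in the coordinate $s_i$, as in (\ref{H1}), shows that $\sqrt{g_t}$ is bounded in
$H^1(\bR)$. So the $g_t$ are uniformly $\frac12$-H\"older continuous. By (\ref{pair}), the repulsion
in (\ref{Hhs}) is at least $\frac12{\rm Av}\,g_t(0)-o(1)$.

Let $j_\e=\e^{-1}\one_{[-\e/2,\e/2]}$. The integral $\int(j_\e*j_\e)g_t$ is the expectation of
$$
 \int\Big(Z^{-1}\sum_ia_t(x_i)j_\e(s-s_i)\Big)^2\rd s ,
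$$
up to diagonal terms of size at most $\lambda/(\e Z)$. Jensen's inequality and the H\"older
bounds give
$$
 g_t(0)\ge\int\vartheta^4\bar\rho_t^{\,2}-C\sqrt\e-\frac\lambda{\e Z}.
$$
With $\e=Z^{-1/2}$, the repulsion is at least
$\frac12{\rm Av}\int\vartheta^4\bar\rho_t^{\,2}-o(1)$.

\medskip
{\it Step 4: Kinetic energy.} Here we need the exact constant. Let $\psi\in C_c^\infty(-S,S)$ be real,
and put $\phi=\chi_t(\omega)\psi(s)$. The inequality $\|(\D_b+i\phi)u\|^2\ge0$ reads
$$
 \|\D_bu\|^2\ge-\langle u,(\bsigma\cdot\nabla\phi+\phi^2)u\rangle .
$$
Replacing $\bsigma\cdot\nabla\phi$ by $-\bn_Z\cdot\nabla\phi=-\chi_t\psi'$ causes an error of at
most $C_\psi t^{-1}\|u_+\|\|u\|$, where $u_+$ is measured on the support of $\phi$. We use Lemma
\ref{lem:aniso} and the fact that $t\sqrt b\ge\sqrt Z$ for $t\ge r$. This gives
\begin{equation}\label{kin}
 K\ge\int(\psi'-\psi^2)\bar\rho_t-C_\psi Z^{-1/2},\qquad r\le t\le1/\Lambda .
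\end{equation}

{\it Step 5: Conclusion.} By Steps 2 and 3 there is $t=t(Z)\in[r,1/\Lambda]$ such that the energy is at
least $K-\bar\rho_t(0)+\frac12\int\vartheta^4\bar\rho_t^{\,2}-o(1)$. By (\ref{H1}), any subsequence has a
further subsequence along which $\sqrt{\bar\rho_t}$ converges uniformly to some $f\in H^1(-S,S)$, with
$\int f^2\le\lambda$. By (\ref{kin}),
$$
 \liminf K\ge\sup_\psi\int(-2\psi ff'-\psi^2f^2)=\int_{-S}^Sf'^2 .
$$
The last equality holds because $f'=0$ almost everywhere on $\{f=0\}$, and the functions $\psi f$ are
dense in $L^2(\{f>0\})$. Finally, $\int(\vartheta f)'^2\le\int f'^2+C/S$ with $C$ independent of $S$.
Using $\vartheta f$ in (\ref{HS}), the lower limit of the energy is at least $E^\HS(\lambda)-C/S$. We now
let $S\to\infty$.

\subsection{Upper bound}

Let $f\in C_c^\infty(-S,S)$ be real, with $0<\int f^2\le\lambda$. Fix a normalized Schwartz function
$\zeta$. Let $G_\omega$ be the beam of Proposition \ref{prop:beam} along the line through $\omega$. By
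(\ref{beam}), uniformly for small $\omega$,
$$
 \|\D_bG_\omega\|^2=\int f'^2+o(1),\qquad\int|T_bG_\omega|^2\,\rd Y=f(s)^2+o(1).
$$
The coordinate $\omega$ is a Lipschitz function that is constant on field lines. Hence (\ref{beam}) also gives
\begin{equation}\label{Gdecay}
 |G_\omega(\varphi_{\omega'}(s))|\le C\sqrt b\,\big(1+\sqrt b\,|\omega-\omega'|\big)^{-3}.
\end{equation}
Define
$$
 \gamma:=\frac{c_ZZ}{\pi R^2r^2}\int_{|\omega|<Rr}|G_\omega\rangle\langle G_\omega|\,\rd\omega ,
$$
where $c_Z\to1$ is chosen so that $\Tr\gamma=\lfloor Z\int f^2\rfloor$. By (\ref{Gdecay}), both
$\int|G_\omega|\,\rd x$ and $\int|G_\omega(x)|\,\rd\omega$ are at most $Cb^{-1/2}$. The Schur test gives
$\|\gamma\|\le CZ/(R^2r^2b)=C/R^2$. We fix $R$ so large that $\gamma\le1$. The density
$\rho=\rho_\gamma/Z$ is at most $Cr^{-2}$.

Let $q(x,t)$ be the integral of $\rho$ over the ball of radius $t$ about a point $x$ with longitudinal
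coordinate $s(x)$. On the support of a beam, and within $o(1)$ of it, the longitudinal coordinate of
Section \ref{sec:cyl} has gradient of length $1+o(1)$. Uniformly for $x\in{\rm supp}\,\rho$ we therefore have
$$
 q(x,t)\le\begin{cases}Ct^3/r^2,&t\le r,\\
 2t\big(f(s(x))^2+o(1)\big),&r\le t\le1/\Lambda,\\
 C\min\{t,1\},&t\ge1/\Lambda.\end{cases}
$$
By (\ref{layer}), $\Lambda^{-1}\rho*|x|^{-1}\le f(s(x))^2+o(1)$ on the support of $\rho$. Hence
$\Lambda^{-1}D(\rho)\le\frac12\int f^4+o(1)$.

For $\Lambda r\le t\le1/\Lambda$, the ball $|x|<t$ contains the part
$|Y|\le\sqrt\Lambda$, $|s|\le(1-C\Lambda^{-1/2})t$ of every beam. Thus
$q(0,t)\ge2t(f(0)^2-o(1))$, and $\Lambda^{-1}\int\rho/|x|\ge f(0)^2-o(1)$.

Lieb's variational principle now bounds the ground state energy of (\ref{Hhs}) by
$\int f'^2-f(0)^2+\frac12\int f^4+o(1)$. Optimizing over $f$ and $S$ proves Theorem \ref{thm:hyper}. \qed

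\appendix
\section{Proof of the technical lemmas}

\subsection{Proof of Lemma \ref{lem:reg} on regular lines}\label{app:lines}

The flow of $\bB$ itself is complete and preserves volume. The set of points whose forward orbit stays in a
given ball has finite volume and is mapped into itself. By Poincar\'e's theorem almost every such point is
recurrent. A field line of finite forward length converges to a zero of $\bB$, so it is bounded and not
recurrent. These lines therefore fill a null set. The same holds in the backward direction.

For closed lines we use an argument familiar from two-term Weyl asymptotics (cf.\ \cite{SV}). Let $\Sigma$ be
an open transversal disc. By the implicit function theorem, the set
$\{(x,s)\in\Sigma\times(0,\infty):\varphi_x(s)\in\Sigma\}$ is a countable union of graphs of $C^1$ functions
$s_k$. A periodic point $x\in\Sigma$ is a fixed point of a return map $x\mapsto\varphi_x(s_k(x))$ with
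$s_k(x)=\ell(x)$. The derivative of a $C^1$ map is the identity at almost every fixed point. At such a point
all solutions of (\ref{Jac}) are $\ell$-periodic. Countably many flow boxes cover $\Omega$, so the first
claim follows.

Finally, if $M\ell(x)<|\bB(x)|$, then $\bB(x)\cdot\bn>0$ along the whole line. This contradicts
$\oint\bn\,\rd s=0$. \qed

\subsection{Proof of Lemma \ref{lem:DM} on the limit theory}\label{app:DM}

(i) We follow Rumin's method \cite{Ru}. Let $P_e=\one(d^2>e)$. The triangle inequality, $\Gamma\le1$ and
(\ref{diag}) give
$$
 (P_e\Gamma P_e)(x,x)\ge\Big(\frac12\Gamma(x,x)-\frac{\sqrt e}\pi-\frac1\ell\Big)_+ .
$$
By (\ref{trace}) and the spectral theorem,
$$
 \tau(d\Gamma d)=\int_0^\infty\tau(P_e\Gamma P_e)\,\rd e\ge
 c\int\big(\Gamma(x,x)-2\ell^{-1}\big)_+^3\,\rd m .
$$
Pointwise optimization over the value of $\Gamma(x,x)$ proves (\ref{LTlines}).

(ii) Let $h=d^2-W$. Apply $h\ge-h_-$ to the functions $\Gamma^{1/2}(\cdot,z)$ and integrate over
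$\rd m(z)$. By (\ref{trace}),
$$
 \int W\rho_\Gamma-\tau(d\Gamma d)\le\tau(\Gamma^{1/2}h_-\Gamma^{1/2})
 =\tau(h_-^{1/2}\Gamma h_-^{1/2})\le\tau(h_-).
$$
The projection $\Gamma=\one(h<-\e)$ satisfies $\Gamma(d^2+\e)\Gamma\le\Gamma W_+\Gamma$. The trace of the
right side is $\int W_+\Gamma(x,x)\,\rd m$, which is finite by (\ref{diag}) and Lemma \ref{lem:reg}. So $\Gamma$ is a
field line density matrix. It gives the value $\tau(h_-\Gamma)$, which increases to $\tau(h_-)$ as
$\e\downarrow0$. \qed

\subsection{Proof of the apriori estimates}\label{app:apriori}

\begin{proof}[Proof of Lemma \ref{lem:LT}]
We estimate the length $L_c(x)$ of the field $b\bB_b$. For $0<\e\le M$ put
$$
 r_1=\frac{|\bB_b(x)|}{2\e},\qquad r_2=(3\e b)^{-1/3}.
$$
Suppose that $r_1\le\e/M$, and that $|\nabla\bB_b|\le\e$ within distance $\max\{r_1,r_2\}$ of $x$.
Within distance $r_1$ we then have $|\bB_b|\ge\e r_1$ and $r_1^k|\nabla^k\bB_b|\le\e r_1$, so
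$L_v\ge r_1$. If $r_1\le r_2$, then $b|\bB_b|\le3\e br_2=r_2^{-2}$ within distance $r_2$, so $L_m\ge r_2$.
In either case $L_c\ge\max\{r_1,r_2\}$, and
\begin{equation}\label{Lc}
 \big(b|\bB_b|+L_c^{-2}\big)L_c^{-1}\le5\e b .
\end{equation}
The two assumptions always hold with $\e=M$. Thus (\ref{ESLT}) gives the bound on $\cP_b$. The bound on
$\cP_b^\DM$ follows from (\ref{LTlines}) and Lemma \ref{lem:reg}.

At almost every zero of $\bB$ we also have $\nabla\bB=0$. At such a point the assumptions hold for any fixed
$\e$ once $b$ is large. Hence (\ref{ESLT}), (\ref{Lc}) and dominated convergence give $\cP_b(t\one_X)\to0$.

To obtain (\ref{53}), insert $W=c\rho^{2/3}\one(1<\rho<R)$ with a small $c$ into
$\int W\rho\le K+C\int(W+W^{5/2})$, and let $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:local}]
We may take $\gamma_b=\one(\D_b^2-W\le e)$. For fixed $b$ its density $\rho$ is bounded, by the diamagnetic
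bound on the heat kernel. So $N_b:=\sup_z\int_{|x-z|<1}\rho$ is finite. Sum the identity
$\|\D_b\chi u\|^2={\rm Re}\,\langle\chi^2u,\D_b^2u\rangle+\|u\nabla\chi\|^2$ over an orthonormal basis of the range of
$\gamma_b$. This gives
\begin{equation}\label{IMS}
 \Tr\D_b^2\chi\gamma_b\chi\le\int\big((e+\|W\|_\infty)\chi^2+|\nabla\chi|^2\big)\rho .
\end{equation}
For $\chi=e^{-|x-z|}$ the right side is at most $CN_b$. Use $\chi\gamma_b\chi$ as a trial state for the
potential $t\one(|x-z|<1)$ in Lemma \ref{lem:LT}, and take the supremum over $z$. We get
$ctN_b\le CN_b+C(t+t^{5/2})b$. A large fixed $t$ gives $N_b\le Cb$.

The first claim now follows from (\ref{IMS}). The other two follow by applying Lemma \ref{lem:LT} to
$\chi\gamma_b\chi$, with $0\le\chi\le1$. In particular $tb^{-1}\int_X\rho\le C+o(1)$ for every $t$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:aniso}]
Normalize $\|\D_bu\|^2+\|u\|^2=1$, and put $P_\pm=\frac12(1\pm\bsigma\cdot\bn_b)$. The identity
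$\D_b^2=\bpi^2+b\bsigma\cdot\bB_b$ gives
$$
 \|\bpi u\|+\|\bpi u_-\|\le C\sqrt b,\qquad\|\D_bu_+\|^2\ge\|\bpi u_+\|^2+cb\|u_+\|^2,
$$
and
$$
 \|\D_bu\|^2=\|\D_bu_+\|^2+\|\D_bu_-\|^2+2\,{\rm Re}\,\langle\bpi u_+,\bpi u_-\rangle .
$$
Differentiating $P_\mp u_\pm=0$ shows that $|P_\mp\bpi u_\pm|\le C|u_\pm|$. Hence
$$
 |\langle\bpi u_+,\bpi u_-\rangle|\le C\|\bpi u_+\|+C\sqrt b\,\|u_+\|\le C\|\D_bu_+\| .
$$
It follows that $\|\D_bu_\pm\|\le C$, and so $b\|u_+\|^2\le C$. The remaining bound follows from
$2\,\bn_b\cdot\bpi u=(\bsigma\cdot\bn_b)\D_bu+\D_b(u_+-u_-)+O(|u|)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:osc} on the oscillation}

Apart from the $x_3$-axis, the field lines of (\ref{hopf}) are round circles. They are the stereographic
images of the Hopf fibers \cite{ES-III}, so $\oint(1+|x|^2)^{-1}\rd s=\pi$ on each of them. We have
$\bA\cdot\bn=w/4=(1+|x|^2)^{-1}$. By continuity, $\nu$ has the same value on all these circles. Hence
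$\theta_Z=\pi(Z-1+\nu)$. By Theorem \ref{thm:super} the two limits exist. They are the energies $E_0$ and $E_\pi$ of
the functional (\ref{EDM}) with all phases equal to $0$ and $\pi$, respectively. Denote the corresponding
functions (\ref{PDM}) by $\cP_0$ and $\cP_\pi$.

Take $\varrho,\mu,\Phi$ from Lemma \ref{lem:dual} for the phase 0. By (\ref{square}) and (\ref{dual}),
\begin{equation}\label{gap}
 E_\pi-E_0\ge\cP_0(\Phi)-\cP_\pi(\Phi).
\end{equation}
On closed lines $\tau(X)=\int\ell^{-1}\Tr X_{L(x)}\,\rd m(x)$, so the supremum (\ref{PDM}) can be taken line by line:
$$
 \cP_\theta(\Phi)=\int\ell^{-1}\Tr_{L^2(L(x))}(d^2-\Phi)_-\,\rd m(x).
$$

We claim that $\mu\to\infty$ as $\lambda\to0$. Indeed, $\cP_0(\Phi)\le-E_0\to0$ by (\ref{dual}) and
(\ref{Vrho}), while $\varrho*|x|^{-1}$ stays bounded. On the other hand $\cP_0(V-C)>0$ for every $C$. This is
because $|s|^{-1}$ is not integrable at zero, so that $d^2-V+C$ has a negative eigenvalue on all lines that pass
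sufficiently close to the nucleus. The claim follows, and the same observation gives $\cP_0(\Phi)>0$.

Fix $\lambda$ so small that $\mu>\pi^2$. On a given circle let $x_0$ be a point closest to the origin, and let
$t$ be the arc distance from $x_0$. Then $|x|\ge|x-x_0|/2\ge t/\pi$. On functions that vanish at $x_0$, Hardy's
inequality gives
$$
 d^2-\Phi\ge\frac1{4t^2}-\frac\pi t+\mu>0 .
$$
For either phase there is therefore at most one negative eigenvalue on each circle. The lowest periodic
eigenvalue lies strictly below the lowest antiperiodic one. Since $\cP_0(\Phi)>0$, we get
$\cP_0(\Phi)>\cP_\pi(\Phi)$, and (\ref{gap}) gives $E_\pi>E_0$. \qed

\begin{thebibliography}{LSY-II}

\bibitem[BSY]{BSY} B. Baumgartner, J. P. Solovej and J. Yngvason: {\sl Atoms in strong magnetic fields: the
high field limit at fixed nuclear charge}, Commun. Math. Phys. {\bf 212}, 703--724 (2000)

\bibitem[Co]{Co} A. Connes: {\sl Sur la th\'eorie non commutative de l'int\'egration}, Lecture Notes in Math.
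{\bf 725}, 19--143, Springer (1979)

\bibitem[E]{E} L. Erd\H os: {\sl Recent developments in quantum mechanics with magnetic fields},
arXiv:math-ph/0510055

\bibitem[ES]{ES} L. Erd\H os and J. P. Solovej: {\sl Uniform Lieb-Thirring inequality for the three dimensional
Pauli operator with a strong non-homogeneous magnetic field}, Ann. Henri Poincar\'e {\bf 5}, 671--741 (2004)

\bibitem[ES-I]{ES-I} L. Erd\H os and J. P. Solovej: {\sl Semiclassical eigenvalue estimates for the Pauli operator
with strong non-homogeneous magnetic fields. I}, Duke Math. J. {\bf 96}, 127--173 (1999)

\bibitem[ES-II]{ES-II} L. Erd\H os and J. P. Solovej: {\sl Semiclassical eigenvalue estimates for the Pauli operator
with strong non-homogeneous magnetic fields. II}, Commun. Math. Phys. {\bf 188}, 599--656 (1997)

\bibitem[ES-III]{ES-III} L. Erd\H os and J. P. Solovej: {\sl The kernel of Dirac operators on $S^3$ and $\bR^3$},
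Rev. Math. Phys. {\bf 13}, 1247--1280 (2001)

\bibitem[ES-IV]{ES-IV} L. Erd\H os and J. P. Solovej: {\sl Magnetic Lieb-Thirring inequalities with optimal
dependence on the field strength}, J. Stat. Phys. {\bf 116}, 475--506 (2004)

\bibitem[L]{L} E. H. Lieb: {\sl Variational principle for many-fermion systems}, Phys. Rev. Lett. {\bf 46},
457--459 (1981)

\bibitem[LO]{LO} E. H. Lieb and S. Oxford: {\sl Improved lower bound on the indirect Coulomb energy},
Int. J. Quantum Chem. {\bf 19}, 427--439 (1981)

\bibitem[LSY-I]{LSY-I} E. H. Lieb, J. P. Solovej and J. Yngvason: {\sl Asymptotics of heavy atoms in high magnetic
fields: I. Lowest Landau band regions}, Commun. Pure Appl. Math. {\bf 47}, 513--591 (1994)

\bibitem[LSY-II]{LSY-II} E. H. Lieb, J. P. Solovej and J. Yngvason: {\sl Asymptotics of heavy atoms in high magnetic
fields: II. Semiclassical regions}, Commun. Math. Phys. {\bf 161}, 77--124 (1994)

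\bibitem[LY]{LY} M. Loss and H.-T. Yau: {\sl Stability of Coulomb systems with magnetic fields: III. Zero energy
bound states of the Pauli operator}, Commun. Math. Phys. {\bf 104}, 283--290 (1986)

\bibitem[Ra]{Ra} G. D. Raikov: {\sl Eigenvalue asymptotics for the Pauli operator in strong nonconstant magnetic
fields}, Ann. Inst. Fourier {\bf 49}, 1603--1636 (1999)

\bibitem[R]{R} J. Ralston: {\sl Gaussian beams and the propagation of singularities}, MAA Stud. Math. {\bf 23},
206--248 (1982)

\bibitem[Ru]{Ru} M. Rumin: {\sl Balanced distribution-energy inequalities and related entropy bounds},
Duke Math. J. {\bf 160}, 567--597 (2011)

\bibitem[SV]{SV} Yu. Safarov and D. Vassiliev: {\sl The Asymptotic Distribution of Eigenvalues of Partial
Differential Operators}, Amer. Math. Soc. (1997)

\bibitem[Sa-1]{Sa-1} N. Savale: {\sl Koszul complexes, Birkhoff normal form and the magnetic Dirac operator},
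arXiv:1511.08545

\bibitem[Sa-2]{Sa-2} N. Savale: {\sl A Gutzwiller type trace formula for the magnetic Dirac operator},
arXiv:1806.10956

\end{thebibliography}
\end{document}
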